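\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Non-vanishing for orthogonal Rankin--Selberg $L$-functions}
\author{Claude}
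\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\pi'$ be self-dual regular algebraic cuspidal representations of $\GL_n$ over $\Q$, of level one and of the same type. We show that every set of at least $C_nK^{\lfloor n^2/4\rfloor}/\sqrt{\log K}$ such representations of weight at most $K$ contains a pair with $L(1/2,\pi\times\pi')>0$. In particular, for $100\%$ of the Hecke eigenforms $f$ of level one there is an eigenform $f'\neq f$ with $L(1/2,\Sym^2f\times\Sym^2f')>0$. Together with Arthur's classification, which is used only to count the family, our bound gives the corresponding statement for orthogonal representations in every rank.

We treat the first moment as a quadratic form and compare it with a positive semi-definite one. The main ingredient is an approximate functional equation, built from the heat kernel on $\Z$, whose weights stay positive definite when the conductor of $\pi\times\pi'$ drops.

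In the orthogonal case the number of pairs is only the square root of their typical conductor. Hence even square-root cancellation over the family would not by itself evaluate the first moment. We pass this barrier by a power of the logarithm, without any information on the distribution of Hecke eigenvalues in the family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of non-vanishing result}

The central value $L(1/2,\chi)$ of a real primitive Dirichlet character is expected to be strictly positive. Jutila \cite{Jut} showed that it is non-zero infinitely often, and Soundararajan \cite{Sou} obtained a positive proportion. The analogues in higher degree are the $L$-functions of orthogonal type. Their root numbers equal $1$ and they are expected to be positive at $s=1/2$, but this point is not critical in the sense of Deligne, so algebraicity and congruences cannot be used. A basic supply in every rank is given by the Rankin--Selberg products of two self-dual cuspidal representations of the same type. This paper concerns their non-vanishing in the weight aspect.

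Fix $n=2g+\delta\geq2$ with $\delta\in\{0,1\}$, and put
\begin{equation*}
d:=\lfloor n^2/4\rfloor=g^2+\delta g.
\end{equation*}
For $a\in\frac12\Z_{\geq0}$, let $\phi_a$ be the representation of the Weil group of $\R$ induced from the character $(z/|z|)^{2a}$ of $\C^\times$. Let $\cA_n$ be the set of self-dual cuspidal automorphic representations $\pi$ of $\GL_n$ over $\Q$ that are unramified at every prime and have archimedean parameter
\begin{equation}\label{parameter}
\phi_{a_1}\oplus\cdots\oplus\phi_{a_g}\oplus(\sgn^g)^{\oplus\delta},\qquad a_1>\cdots>a_g>0.
\end{equation}
Here either all $a_j\in\Z$, and $\pi$ is of \emph{orthogonal} type, or $\delta=0$ and all $a_j\in\frac12+\Z$, and $\pi$ is of \emph{symplectic} type. We call $a=(a_1,\dots,a_g)$ the weight of $\pi$. Let $\cA_n(K)$ be the subset with $a_1\leq K$, and let $\cO_n(K)$ consist of its orthogonal members.

\begin{theorem}\label{thm:main}
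Let $n\geq2$ and $K\geq2$. Suppose that the members of $\cS\subset\cA_n(K)$ are all of the same type, and that $L(1/2,\pi\times\pi')\leq0$ for all distinct $\pi,\pi'\in\cS$. Then
\begin{equation*}
|\cS|\ll_n\frac{K^{d}}{\sqrt{\log K}}.
\end{equation*}
\end{theorem}

For $n\not\equiv2\pmod4$ the natural size of $\cO_n(K)$ is $K^d$, so in the orthogonal case the content of the theorem is the logarithmic saving. The first case is $n=3$, where the $L$-functions have degree $9$. Let $\mathcal{H}(K)$ be the set of normalized cuspidal Hecke eigenforms for $\mathrm{SL}_2(\Z)$ of weight at most $K$.

\begin{corollary}\label{cor:sym}
For $100\%$ of the Hecke eigenforms $f$ of level one, there is an eigenform $f'\neq f$ such that $L(1/2,\Sym^2f\times\Sym^2f')>0$. More precisely, let $B\geq1$. For all but $O(B|\mathcal{H}(K)|/\sqrt{\log K})$ of the $f\in\mathcal{H}(K)$, there are at least $B$ such forms $f'\in\mathcal{H}(K)$.
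\end{corollary}

\begin{corollary}\label{cor:all}
Let $n\geq3$ with $n\not\equiv2\pmod4$, and let $B\geq1$. For all but $O_n(B|\cO_n(K)|/\sqrt{\log K})$ of the $\pi\in\cO_n(K)$, there are at least $B$ representations $\pi'\neq\pi$ in $\cO_n(K)$ such that
\begin{equation*}
L(1/2,\pi\times\pi')>0.
\end{equation*}
\end{corollary}

When $n\equiv2\pmod4$ the set $\cO_n(K)$ is empty. For odd $n$, its members are standard transfers of vector-valued Siegel eigenforms of genus $g$; see \cite{Tai}.

\begin{remark}\label{rem:arthur}
Theorem \ref{thm:main} and Corollary \ref{cor:sym} are unconditional. Corollary \ref{cor:all} also needs the lower bound $|\cO_n(K)|\gg K^d$. For $n>3$ we deduce it from work of Ta\"ibi \cite{Tai}, which rests on Arthur's endoscopic classification \cite{Art13}. That classification depends in turn on the twisted weighted fundamental lemma; see \cite[\S1.5]{DGG}.
\end{remark}

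We now describe earlier work. For $n=2$ the Petersson formula gives much finer information, as in the work of Kowalski, Michel, and VanderKam \cite{KMV} in the level aspect and of H.~Wang and X.~Wang \cite{WW} in the weight aspect. For general $n$, Blomer \cite{Blo} studied mean values of $\GL_n\times\GL_n$ $L$-functions in which one factor runs over the whole spectrum. Linn \cite{Lin} recently proved non-vanishing for symmetric square $L$-functions on $\GL_3$, again by averaging over the whole spectrum. Such averages do not isolate the self-dual forms, which have density zero for $n\geq3$ \cite{Kal}. When $\pi$ and $\pi'$ are self-dual of \emph{opposite} types, the central value is related to automorphic periods; see Ginzburg, Jiang, and Rallis \cite{GJR}, and Lapid \cite{Lap} for non-negativity. We are not aware of any previous result giving infinitely many non-zero values $L(1/2,\pi\times\pi')$ in the family of Corollary \ref{cor:sym}, or in the orthogonal families of arbitrary rank.

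The works closest to ours in method are those on large sieve inequalities for arbitrary sets of automorphic forms, beginning with Duke and Kowalski \cite{DK}. Thorner and Zaman \cite{TZ} exploited Cauchy's identity in this context. Lichtman and Pascadi \cite[Proposition~4.4]{LP} formulated the positive semi-definiteness of Rankin--Selberg coefficients, which is our starting point, and Pascadi and Thorner \cite{PT} developed it further. If $C$ is the largest Rankin--Selberg conductor in a set $\cS$, then the large sieve of \cite{PT} is sharp up to a factor $C^{o(1)}$ for sums of length at least $C^{1/2}|\cS|$. We must work at length $C^{1/2}$, and cannot afford to lose even $\sqrt{\log C}$.

Three other ideas are borrowed. The use of a positive definite kernel to bound the size of a set goes back to Delsarte \cite{Del}. The discarding of non-negative terms in a moment is familiar from the resonance method of Aistleitner \cite{Ais} and of Bondarenko and Seip \cite{BS}. Bounding error terms by the very operator norm under study is a device from Heath-Brown's quadratic large sieve \cite{HB}.

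\subsection{Statement of results on the first moment}\label{sec:results}

We work in small boxes of weights. Fix the weight $c$ of a member of $\cA_n$. With $c_0:=\infty$ and $c_{g+1}:=0$, define
\begin{equation*}
H_j:=4\min\{c_{j-1}-c_j,\ c_j-c_{j+1}\}\geq2\qquad(1\leq j\leq g).
\end{equation*}
Let $\mathcal{X}$ be the following collection of $2d-g$ linear forms in $(a,b)\in\C^g\times\C^g$:
\begin{equation}\label{forms}
a_i+b_j\ \ (\text{all }i,j),\qquad a_i-b_j,\ b_i-a_j\ \ (i<j),\qquad a_j,\ b_j\ \ (\text{all }j,\text{ only if }\delta=1).
\end{equation}
Each $x\in\mathcal{X}$ satisfies $x(c,c)\geq1$. Put
\begin{equation}\label{Ydef}
Y_0:=\prod_{x\in\mathcal{X}}x(c,c)\qquad\text{and}\qquad Y:=Y_0H_1\cdots H_g\geq4c_1\geq2.
\end{equation}
Let $0<\eta\leq1/(32g)$ be a small constant, to be chosen in terms of $n$ only. Let $\cB(c)$ be the set of $\pi\in\cA_n$ whose weight $a$ satisfies
\begin{equation}\label{box}
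a-c\in(2\Z)^g\qquad\text{and}\qquad|a_j-c_j|\leq\eta H_j\quad(1\leq j\leq g).
\end{equation}
The analytic conductor of $\pi\times\pi'$ is $O(Y^2)$ for $\pi,\pi'\in\cB(c)$.

Write $\lambda_\pi(m)$ and $\lambda_{\pi\times\pi'}(m)$ for the Dirichlet coefficients of $L(s,\pi)$ and $L(s,\pi\times\pi')$. They are real. Given a finite non-empty set $\cS\subset\cB(c)$ and $w\in\R^{\cS}$, denote
\begin{equation}\label{norm}
P_\pi:=\exp\Big(\sum_{p\leq Y}\frac{\lambda_\pi(p)^2}{p}\Big),\qquad D_\pi:=\frac{Y^{1/2}P_\pi}{\log Y},\qquad\|w\|^2:=\sum_{\pi\in\cS}D_\pi w_\pi^2.
\end{equation}
In Section \ref{sec:afe} we construct two real symmetric matrices $E$ and $Q$ indexed by $\cS$; see \eqref{Edef} and \eqref{Qdef}. We write $E(w)$ and $Q(w)$ for the associated quadratic forms, and set
\begin{equation*}
\Delta:=\max_{\|w\|=1}Q(w).
\end{equation*}
The first proposition says that $E(w)$ is a weighted first moment, up to its diagonal.

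\begin{prop}\label{prop:moment}
If $\pi,\pi'\in\cS$ are distinct, then $E(\pi,\pi')$ is a positive multiple of $L(1/2,\pi\times\pi')$. Moreover $E(\pi,\pi)\ll_nD_\pi$.
\end{prop}

\begin{prop}\label{prop:compare}
The form $Q$ is positive semi-definite. If $\eta$ is small enough in terms of $n$, then
\begin{equation*}
|E(w)-Q(w)|\leq\tfrac14\Delta\|w\|^2\qquad\text{for all }w\in\R^{\cS}.
\end{equation*}
\end{prop}

\begin{prop}\label{prop:lower}
We have $\Delta\gg_n|\cS|\,Y^{-1/2}(\log Y)^{1/2}$.
\end{prop}

Propositions \ref{prop:moment} and \ref{prop:compare} are proved in Section \ref{sec:compare}, and Proposition \ref{prop:lower} in Section \ref{sec:lower}. Fix $\eta$ as in Proposition \ref{prop:compare}. We then obtain a local form of Theorem \ref{thm:main}, which is summed over boxes in Section \ref{sec:final}.

\begin{corollary}\label{cor:box}
Let $\cS\subset\cB(c)$, and suppose that $L(1/2,\pi\times\pi')\leq0$ for all distinct $\pi,\pi'\in\cS$. Then $|\cS|\ll_nY^{1/2}(\log Y)^{-1/2}$.
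\end{corollary}

\begin{proof}
We may assume that $\cS$ is finite and non-empty. Choose $w$ with $\|w\|=1$ and $Q(w)=\Delta$, and let $v_\pi:=|w_\pi|$. Proposition \ref{prop:compare} gives $E(w)\geq3\Delta/4$ and $E(v)\geq-\Delta/4$. On the other hand $w_\pi w_{\pi'}+v_\pi v_{\pi'}\geq0$, and the off-diagonal entries of $E$ are non-positive by Proposition \ref{prop:moment}. Hence
\begin{equation*}
\frac{\Delta}{2}\leq E(w)+E(v)\leq2\sum_{\pi\in\cS}w_\pi^2E(\pi,\pi)\ll1.
\end{equation*}
Now apply Proposition \ref{prop:lower}.
\end{proof}

\begin{remark}
We do not obtain an asymptotic formula for the first moment, nor a positive proportion of non-vanishing among all pairs $(\pi,\pi')$. We also do not show that the exceptional sets in Corollaries \ref{cor:sym} and \ref{cor:all} are empty.
\end{remark}

\section{High level sketch}

This section is heuristic, and only the conventions at its end are used later. We take $n=3$ and weights $a\asymp K$. Then $Y\asymp K^4$, and the whole family has about $K^2\asymp Y^{1/2}$ members.

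\subsection{The barrier}

Pretend that $L(1/2,\pi\times\pi')$ is twice the sum of $\lambda_{\pi\times\pi'}(m)m^{-1/2}$ over $m\leq Y$. For each $m$ the matrix $(\lambda_{\pi\times\pi'}(m))_{\pi,\pi'}$ is positive semi-definite. Keeping only $m=1$, we find that
\begin{equation}\label{sketch}
\sum_{\pi,\pi'\in\cS}\ \sum_{m\leq Y}\frac{\lambda_{\pi\times\pi'}(m)}{\sqrt m}\geq|\cS|^2.
\end{equation}
If no central value is positive, then the left side is at most its diagonal. Since $L(s,\pi\times\pi)$ has a pole, the diagonal is about $|\cS|Y^{1/2}$. This gives $|\cS|\ll Y^{1/2}$, which is exactly the trivial bound.

\subsection{The logarithmic gain}

The diagonal term of $\pi$ is really of size $Y^{1/2}P_\pi/\log Y$, and we have little control over $P_\pi$. However, self-duality implies that two of the Schur polynomials making up $\lambda_{\pi\times\pi'}(p^2)$ add up to the non-negative number $\lambda_\pi(p)^2$. Hence the terms $m=r^2$ in \eqref{sketch} are large whenever the diagonal is large. With suitable weights the unknown quantities $P_\pi$ cancel, and we gain a factor $(\log Y)^{1/2}$.

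\subsection{Variation of the conductor}

The true length of the approximate functional equation is about $ab(a+b)(1+|a-b|)$. It depends on the pair, and this destroys positivity in \eqref{sketch}. We cannot treat the discrepancy as an error term, since each individual sum is only known to be $O(Y^{1/2+\varepsilon})$.

The factor $1+|a-b|$ is the serious one. We use the freedom of inserting an even function into the approximate functional equation, and choose one that depends on $a-b$. It turns the gamma factor $\Gamma(s+|a-b|)$ into the Mellin transform of a heat kernel on $\Z$, which is positive definite in $a-b$. The remaining gamma factors vary analytically in $(a,b)$, and we expand them in power series over a small box. We also give the cutoff a tail of order $1/y$, so that the constant term of the expansion dominates all the others pointwise. The other terms then contribute a small multiple of the operator norm $\Delta$, and can be absorbed.

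\subsection{Conventions}

Implied constants may depend on $n$. They do not depend on $c$, $K$, $\cS$, or the representations involved unless this is indicated, and before Section \ref{sec:final} they do not depend on $\eta$. The weights of $\pi$ and $\pi'$ are always denoted by $a$ and $b$. The letter $p$ denotes a prime, $\mu$ is the M\"obius function, and $\omega(r)$ is the number of prime factors of $r$. We put $\Gamma_\R(s):=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s):=2(2\pi)^{-s}\Gamma(s)$.

\section{Preliminaries}

\subsection{Rankin--Selberg $L$-functions}

The central character of $\pi\in\cA_n$ has order at most two and is unramified at every prime, so it is trivial. Since $\det\phi_a=\sgn^{2a+1}$, it follows that $g$ is even if $\pi$ is orthogonal and $\delta=0$.

\begin{lemma}\label{lem:fe}
Let $\pi,\pi'\in\cB(c)$ be distinct, and put
\begin{equation*}
L_\infty(s):=\prod_{i,j=1}^g\Gamma_\C(s+a_i+b_j)\Gamma_\C(s+|a_i-b_j|)\cdot\Big(\Gamma_\R(s)\prod_{j=1}^g\Gamma_\C(s+a_j)\Gamma_\C(s+b_j)\Big)^{\delta}.
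\end{equation*}
Then $\Lambda(s):=L_\infty(s)L(s,\pi\times\pi')$ is entire, is bounded in vertical strips, and satisfies $\Lambda(s)=\Lambda(1-s)$.
\end{lemma}

\begin{proof}
We have $\phi_a\otimes\phi_b=\phi_{a+b}\oplus\phi_{|a-b|}$ and $\phi_a\otimes\sgn=\phi_a$. The local factors of $\phi_a$ are $\Gamma_\C(s+a)$ and $i^{2a+1}$ \cite{Kna}. Thus $L_\infty$ is the archimedean factor of $\pi\times\pi'$. The two representations are distinct, self-dual, and have trivial central character. By \cite{JPSS,Sha,MW,GS}, the function $\Lambda$ is entire and bounded in vertical strips, and $\Lambda(s)=\epsilon\Lambda(1-s)$. As there is no ramification,
\begin{equation*}
\epsilon=\prod_{j,k=1}^gi^{4\max\{a_j,b_k\}+2}\cdot\Big(\prod_{j=1}^gi^{2a_j+2b_j+2}\Big)^\delta.
\end{equation*}
In the symplectic case every factor of the first product is $1$, and $\delta=0$. In the orthogonal case $a_j+b_j$ is even by \eqref{box}, so $\epsilon=(-1)^{g^2+\delta g}$. This equals $1$ because $g$ is even when $\delta=0$.
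\end{proof}

\subsection{Cauchy's identity}

Every $\pi\in\cA_n$ satisfies the Ramanujan conjecture, by work of Clozel \cite{Clo} and Caraiani \cite{Car}; see also \cite[\S8.2]{CL}. That is, its Satake parameters at every prime have absolute value $1$. By self-duality they are stable under complex conjugation.

Let $\cP(m)$ be the set of families $\nu=(\nu_p)_p$, where $\nu_p$ is a partition of the exponent of $p$ in $m$ into at most $n$ parts. Let $s_\nu(\pi)\in\R$ be the product over $p$ of the Schur polynomials $s_{\nu_p}$, evaluated at the Satake parameters of $\pi$ at $p$. Cauchy's identity (see \cite[\S3]{TZ}) states that
\begin{equation}\label{cauchy}
\lambda_{\pi\times\pi'}(m)=\sum_{\nu\in\cP(m)}s_\nu(\pi)s_\nu(\pi').
\end{equation}
Since $s_{(2)}+s_{(1,1)}=s_{(1)}^2$, for squarefree $r$ we also have
\begin{equation}\label{squares}
\sum_{\nu\in\cP(r^2)}s_\nu(\pi)=\lambda_\pi(r)^2\qquad\text{and}\qquad|\cP(r^2)|=2^{\omega(r)}.
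\end{equation}

\subsection{Sums of multiplicative functions}

\begin{lemma}\label{lem:mult}
Let $Y\geq2$ and $\pi\in\cA_n$, and let $P_\pi$ and $D_\pi$ be as in \eqref{norm}. Then
\begin{equation}\label{upper}
\sum_{m\geq1}\frac{\lambda_{\pi\times\pi}(m)}{\sqrt m}\min\Big\{\Big(\frac Ym\Big)^{1/4},\Big(\frac Ym\Big)^{3/4}\Big\}\ll_nD_\pi
\end{equation}
and
\begin{equation}\label{lower}
T_\pi:=\sum_{r\leq\sqrt Y}\frac{\mu^2(r)\lambda_\pi(r)^2}{2^{\omega(r)}r}\gg_nP_\pi^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\lambda_{\pi\times\pi}$ is multiplicative, non-negative, and bounded by the $n^2$-fold divisor function, and $\lambda_{\pi\times\pi}(p)=\lambda_\pi(p)^2$. The standard upper bound for such functions \cite[Theorem~III.3.5]{Ten} gives, for $x\geq2$,
\begin{equation*}
\sum_{m\leq x}\lambda_{\pi\times\pi}(m)\ll\frac{x}{\log x}\sum_{m\leq x}\frac{\lambda_{\pi\times\pi}(m)}m\ll xh(x),\qquad h(x):=\frac1{\log x}\exp\Big(\sum_{p\leq x}\frac{\lambda_\pi(p)^2}p\Big).
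\end{equation*}
If $2\leq x\leq Y$, then $h(x)/h(Y)\leq\log Y/\log x\ll(Y/x)^{1/8}$. If $x\geq Y$, then Mertens' estimate gives $h(x)/h(Y)\ll(\log x/\log Y)^{n^2}\ll(x/Y)^{1/8}$. Hence the terms $x/2\leq m\leq x$ contribute $O(Y^{1/2}h(Y)\min\{x/Y,Y/x\}^{1/8})$ to \eqref{upper}. Summing over $x=2,4,8,\dots$ proves \eqref{upper}.

For \eqref{lower}, let $f(r):=\mu^2(r)2^{-\omega(r)}\lambda_\pi(r)^2$, let $z:=Y^\varepsilon$ with $0<\varepsilon<1$, and let $\Pi:=\prod_{p\leq z}(1+f(p)/p)$. Then
\begin{equation*}
\sum_{\substack{r>\sqrt Y\\p\mid r\Rightarrow p\leq z}}\frac{f(r)}r\leq\frac2{\log Y}\sum_{p\mid r\Rightarrow p\leq z}\frac{f(r)\log r}r\leq\frac{2\Pi}{\log Y}\sum_{p\leq z}\frac{f(p)\log p}p\ll\varepsilon\Pi.
\end{equation*}
Fixing $\varepsilon$ small in terms of $n$, we get $T_\pi\geq\Pi/2$. Finally $\Pi\gg P_\pi^{1/2}$, since $f(p)=\lambda_\pi(p)^2/2\leq n^2$ and $\sum_{z<p\leq Y}1/p\ll1$.
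\end{proof}

\section{An approximate functional equation with positive definite weights}\label{sec:afe}

In this section we construct the matrices $E$ and $Q$. The $g$ gamma factors $\Gamma_\C(s+|a_j-b_j|)$ are treated first, and then all the others.

\subsection{The heat kernel}

For $H\geq2$ let $\sigma:=(H-H^{-1})/2$, so that $3H/8\leq\sigma\leq H/2$. For $t>0$, $|\theta|\leq\pi$, and $\tau\in\Z$, define
\begin{equation*}
k_H(\theta,t):=\frac{(Ht)^{1/2}}{2\pi}\exp\Big(-\frac tH-\sigma t(1-\cos\theta)\Big),\qquad\widehat k_H(\tau,t):=\int_{-\pi}^\pi k_H(\theta,t)e^{i\tau\theta}\,d\theta.
\end{equation*}
Then $k_H>0$, and $\widehat k_H$ is real and even in $\tau$.

\begin{lemma}\label{lem:heat}
Let $H\geq2$ and $\tau\in\Z$.
\begin{enumerate}[(a)]
\item If $H\leq t\leq2H$ and $|\theta|\leq1/H$, then $k_H(\theta,t)\gg H$.
\item For all $t>0$ we have $|\widehat k_H(\tau,t)|\leq\widehat k_H(0,t)\ll e^{-t/H}$.
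\item There is an even entire function $G_{H,\tau}$ with $G_{H,\tau}(0)>0$ such that
\begin{equation}\label{mellin}
\int_0^\infty\widehat k_H(\tau,t)t^u\frac{dt}t=G_{H,\tau}(u)\frac{\Gamma(1/2+|\tau|+u)}{\Gamma(1/2+|\tau|)}\qquad(\Re u>-1/2).
\end{equation}
It satisfies $G_{H,\tau}(u)\ll_{H,\tau}e^{2|u|}$ for $|\Re u|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the range of (a) we have $t/H\leq2$ and $\sigma t(1-\cos\theta)\leq1/2$. For (b), use $1-\cos\theta\gg\theta^2$ to see that the integral of $e^{-\sigma t(1-\cos\theta)}$ is $O((Ht)^{-1/2})$.

Part (c) is the classical evaluation of the Laplace transform of a Bessel function as a Legendre function. We give the details, assuming as we may that $\tau\geq0$. Put $A:=\sigma+1/H$, so that $A^2-\sigma^2=1$. Then
\begin{equation*}
\widehat k_H(\tau,t)=(Ht)^{1/2}e^{-At}I_\tau(\sigma t),\qquad I_\tau(z)=\sum_{k\geq0}\frac{(z/2)^{\tau+2k}}{k!\,(\tau+k)!}.
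\end{equation*}
Integrate term by term, and use $\Gamma(v+2k)=\Gamma(v)4^k(\frac v2)_k(\frac{v+1}2)_k$ with $v=1/2+\tau+u$. This gives \eqref{mellin} with
\begin{equation*}
G_{H,\tau}(u):=\Big(\frac HA\Big)^{1/2}\frac{\Gamma(1/2+\tau)}{\tau!}\Big(\frac\sigma{2A}\Big)^\tau A^{-u}\,{}_2F_1\Big(\frac{\tau+\frac12+u}2,\frac{\tau+\frac32+u}2;\tau+1;\frac{\sigma^2}{A^2}\Big).
\end{equation*}
This is entire in $u$ and positive at $u=0$. Now apply Euler's transformation
\begin{equation*}
{}_2F_1(\alpha,\beta;\gamma;z)=(1-z)^{\gamma-\alpha-\beta}\,{}_2F_1(\gamma-\beta,\gamma-\alpha;\gamma;z).
\end{equation*}
Here $1-z=A^{-2}$ and $\gamma-\alpha-\beta=-u$, while the pair $(\gamma-\beta,\gamma-\alpha)$ is obtained from $(\alpha,\beta)$ by $u\mapsto-u$. Hence $G_{H,\tau}$ is even. For $0\leq\Re u\leq1$ the left side of \eqref{mellin} is $O_H(1)$, so the growth bound follows from Stirling's formula and evenness.
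\end{proof}

\subsection{The remaining gamma factors}

Let $\mathcal{D}$ be the polydisc of all $(a,b)\in\C^g\times\C^g$ with $|a_j-c_j|\leq H_j/16$ and $|b_j-c_j|\leq H_j/16$ for every $j$. If a form $x\in\mathcal{X}$ involves the index $j$, then $x(c,c)\geq H_j/4$. Therefore
\begin{equation}\label{xclose}
|x(a,b)-x(c,c)|\leq\tfrac12x(c,c)\qquad\text{for }(a,b)\in\mathcal{D}.
\end{equation}
For $(a,b)\in\mathcal{D}$ and $y>0$ define
\begin{align*}
R_{a,b}(u)&:=(2\pi)^{-2du}\Big(\frac{\Gamma_\R(1/2+u)}{\Gamma_\R(1/2)}\Big)^\delta\prod_{x\in\mathcal{X}}\frac{\Gamma(1/2+x(a,b)+u)}{\Gamma(1/2+x(a,b))\,x(c,c)^u},\\
V_{a,b}(y)&:=\frac1{2\pi i}\int_{(3/4)}R_{a,b}(u)\frac{e^{u^2}}{1-u^2}y^{-u}\frac{du}u.
\end{align*}
Interchanging $a$ and $b$ permutes $\mathcal{X}$, so $V_{a,b}=V_{b,a}$. This function is real when $a$ and $b$ are real. We abbreviate $V:=V_{c,c}$.

\begin{lemma}\label{lem:V}
For each $y>0$, the function $V_{a,b}(y)$ is holomorphic in $(a,b)$ on a neighborhood of $\mathcal{D}$. Uniformly for $(a,b)\in\mathcal{D}$ and $y>0$, we have
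\begin{equation*}
|V_{a,b}(y)|\ll_n\min\{1,y^{-1}\}\ll_nV(y),
\end{equation*}
and $V(y)$ is positive.
\end{lemma}

\begin{proof}
Let $-1/4\leq\Re u\leq5/4$ and $x\in\mathcal{X}$, and write $x_0:=x(c,c)\geq1$. The factor of $R_{a,b}(u)$ attached to $x$ equals
\begin{equation*}
\exp\Big(\int_0^u\Big(\frac{\Gamma'}\Gamma\big(\tfrac12+x(a,b)+v\big)-\log x_0\Big)dv\Big).
\end{equation*}
By \eqref{xclose}, on the segment of integration the point $z=1/2+x(a,b)+v$ satisfies $\Re z\geq x_0/2$ and $|z|\leq2x_0+|u|$. There $\Gamma'(z)/\Gamma(z)=\log z+O(1)$, so
\begin{equation}\label{Rbound}
|R_{a,b}(u)|\leq\exp\big(O((1+|u|)\log(2+|u|))\big).
\end{equation}
The same holds on a slightly larger polydisc, which gives holomorphy. If $y\leq1$, move the contour to $\Re u=-1/4$, crossing the pole at $u=0$. If $y\geq1$, move it to $\Re u=5/4$, crossing the pole at $u=1$. In view of \eqref{Rbound} and the factor $e^{u^2}$, this proves the upper bound.

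For the lower bound, note that $\Gamma(v+u)/\Gamma(v)$ for $v>0$ is the $u$-th moment of a gamma random variable, and $e^{u^2}$ is the $u$-th moment of a log-normal one. Multiplying independent variables, we find a positive random variable $Z$ with $\mathbb{E}[Z^u]=R_{c,c}(u)e^{u^2}$ for $\Re u>-1/2$. Let $U$ be independent of $Z$, with density $\frac12e^{-|v|}$ on $\R$. Then $\mathbb{E}[e^{uU}]=(1-u^2)^{-1}$ for $|\Re u|<1$, and $\mathbb{P}(e^U>y)\geq\frac12\min\{1,y^{-1}\}$. By Mellin inversion,
\begin{equation*}
V(y)=\mathbb{P}(Ze^U>y)\geq\tfrac12\mathbb{E}\big[\min\{1,Z/y\}\big]\geq\tfrac12\min\{1,y^{-1}\}\,\mathbb{E}\big[\min\{1,Z\}\big].
\end{equation*}
Finally $\mathbb{E}[Z^{-1/4}]\ll1$ by \eqref{Rbound}. By Markov's inequality, $Z\gg1$ with probability at least $1/2$, so the last expectation is $\gg1$.
\end{proof}

\subsection{The two quadratic forms}

For $t\in(0,\infty)^g$ write $d^\times t:=\prod_jdt_j/t_j$, and for $m\geq1$ put
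\begin{equation*}
y(m,t):=\frac m{Y_0t_1\cdots t_g}.
\end{equation*}
For $\pi,\pi'\in\cS$, not necessarily distinct, define
\begin{align}
E(\pi,\pi')&:=\sum_{m\geq1}\frac{\lambda_{\pi\times\pi'}(m)}{\sqrt m}\int V_{a,b}(y(m,t))\prod_{j=1}^g\widehat k_{H_j}(a_j-b_j,t_j)\,d^\times t,\label{Edef}\\
Q(\pi,\pi')&:=\sum_{m\geq1}\frac{\lambda_{\pi\times\pi'}(m)}{\sqrt m}\int V(y(m,t))\prod_{j=1}^g\widehat k_{H_j}(a_j-b_j,t_j)\,d^\times t.\label{Qdef}
\end{align}
For $\alpha\in\{1/4,3/4\}$ we have $\min\{1,y^{-1}\}\leq y^{-\alpha}$. By Lemmas \ref{lem:heat}(b) and \ref{lem:V}, both integrals over $t$ converge absolutely and are
\begin{equation}\label{weightbound}
\ll\Big(\frac{Y_0}m\Big)^\alpha\prod_{j=1}^g\int_0^\infty e^{-t_j/H_j}t_j^\alpha\frac{dt_j}{t_j}\ll\Big(\frac Ym\Big)^\alpha.
\end{equation}
Taking $\alpha=3/4$ shows that the sums over $m$ converge absolutely. Both matrices are real and symmetric.

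\section{Proof of Propositions \ref{prop:moment} and \ref{prop:compare}}\label{sec:compare}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
By \eqref{weightbound} and \eqref{upper},
\begin{equation}\label{diag}
|E(\pi,\pi)|+|Q(\pi,\pi)|\ll D_\pi.
\end{equation}

Now let $\pi\neq\pi'$, and put $\tau_j:=a_j-b_j\in\Z$. By \eqref{xclose}, the numbers $x(a,b)$ for $x\in\mathcal{X}$ are positive. Together with $|\tau_1|,\dots,|\tau_g|$, they are precisely the $2d$ shifts in the factors $\Gamma_\C$ of Lemma \ref{lem:fe}. Thus
\begin{equation}\label{ratio}
\frac{L_\infty(1/2+u)}{L_\infty(1/2)}=R_{a,b}(u)Y_0^u\prod_{j=1}^g\frac{\Gamma(1/2+|\tau_j|+u)}{\Gamma(1/2+|\tau_j|)}.
\end{equation}
By Lemma \ref{lem:heat}(c), the function
\begin{equation*}
G(u):=\frac{e^{u^2}}{1-u^2}\prod_{j=1}^gG_{H_j,\tau_j}(u)
\end{equation*}
is even, and is holomorphic and rapidly decaying in the strip $|\Re u|\leq3/4$. Also $G(0)>0$. Consider
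\begin{equation*}
J:=\frac1{2\pi i}\int_{(3/4)}\frac{\Lambda(1/2+u)}{L_\infty(1/2)}G(u)\frac{du}u.
\end{equation*}
Moving the contour to $\Re u=-3/4$ and applying Lemma \ref{lem:fe}, we obtain $2J=G(0)L(1/2,\pi\times\pi')$. On the other hand, \eqref{ratio} and \eqref{mellin} give
\begin{equation*}
J=\frac1{2\pi i}\int_{(3/4)}L(1/2+u,\pi\times\pi')R_{a,b}(u)\frac{e^{u^2}Y_0^u}{1-u^2}\prod_{j=1}^g\Big(\int_0^\infty\widehat k_{H_j}(\tau_j,t_j)t_j^u\frac{dt_j}{t_j}\Big)\frac{du}u.
\end{equation*}
We open the Dirichlet series and integrate over $u$ first, which is permitted by absolute convergence. The result is $J=E(\pi,\pi')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Let $\Omega$ be the set of quadruples $(m,\nu,t,\theta)$ with $m\geq1$, $\nu\in\cP(m)$, $t\in(0,\infty)^g$, and $\theta\in[-\pi,\pi]^g$. Give it the positive measure
\begin{equation*}
d\xi:=m^{-1/2}\prod_{j=1}^gk_{H_j}(\theta_j,t_j)\,d\theta\,d^\times t,
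\end{equation*}
with counting measure in $m$ and $\nu$, and view $y=y(m,t)$ as a function on $\Omega$. For $w\in\R^\cS$ set
\begin{equation*}
\Phi_w(\nu,\theta):=\sum_{\pi\in\cS}w_\pi s_\nu(\pi)e^{i\theta\cdot(a-c)}.
\end{equation*}
By \eqref{diag} and \eqref{cauchy}, each summand is square-integrable against $V(y)\,d\xi$. Expanding the square and using \eqref{cauchy} again, we obtain
\begin{equation}\label{Qsquare}
Q(w)=\int_\Omega|\Phi_w|^2\,V(y)\,d\xi\geq0.
\end{equation}

For $\pi\in\cS$, let $z_\pi\in\R^g$ have coordinates $16(a_j-c_j)/H_j$. These are at most $16\eta\leq1/2$ in absolute value. Lemma \ref{lem:V} and Cauchy's estimates on $\mathcal{D}$ give an expansion over multi-indices
\begin{equation*}
V_{a,b}(y)=\sum_{\alpha,\beta\in\Z_{\geq0}^g}V^{\alpha,\beta}(y)z_\pi^\alpha z_{\pi'}^\beta,\qquad V^{0,0}=V,\qquad|V^{\alpha,\beta}(y)|\leq C_0V(y),
\end{equation*}
where $C_0$ depends only on $n$. Let $z^\alpha w$ denote the vector $(z_\pi^\alpha w_\pi)_\pi$, so that $\|z^\alpha w\|\leq(16\eta)^{|\alpha|}\|w\|$. Inserting the expansion into \eqref{Edef}, we get by dominated convergence that
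\begin{equation*}
E(w)-Q(w)=\sum_{(\alpha,\beta)\neq(0,0)}\int_\Omega\Phi_{z^\alpha w}\overline{\Phi_{z^\beta w}}\,V^{\alpha,\beta}(y)\,d\xi.
\end{equation*}
By the Cauchy--Schwarz inequality and \eqref{Qsquare}, the term $(\alpha,\beta)$ has absolute value at most
\begin{equation*}
C_0Q(z^\alpha w)^{1/2}Q(z^\beta w)^{1/2}\leq C_0(16\eta)^{|\alpha|+|\beta|}\Delta\|w\|^2.
\end{equation*}
Hence $|E(w)-Q(w)|\leq C_0\big((1-16\eta)^{-2g}-1\big)\Delta\|w\|^2$. Since $C_0$ does not depend on $\eta$, the claim follows on taking $\eta$ small.
\end{proof}

\section{Choosing the test vector: proof of Proposition \ref{prop:lower}}\label{sec:lower}

We bound $Q$ from below on non-negative vectors by keeping only the terms $m=r^2$ in \eqref{Qsquare}, and then optimize over the vector.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $w\in\R^\cS$ have non-negative entries, and suppose that
\begin{equation}\label{region}
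H_j\leq t_j\leq2H_j\qquad\text{and}\qquad|\theta_j|\leq1/H_j\qquad(1\leq j\leq g).
\end{equation}
By \eqref{box} we have $|\theta\cdot(a-c)|\leq g\eta\leq1$, so $\cos(\theta\cdot(a-c))\geq1/2$ for every $\pi\in\cS$. Recalling $T_\pi$ from \eqref{lower} and using \eqref{squares}, we deduce that
\begin{equation*}
\frac12\sum_{\pi\in\cS}w_\pi T_\pi\leq\Re\sum_{r\leq\sqrt Y}\frac{\mu^2(r)}{2^{\omega(r)}r}\sum_{\nu\in\cP(r^2)}\Phi_w(\nu,\theta).
\end{equation*}
Apply the Cauchy--Schwarz inequality in $(r,\nu)$. Since $|\cP(r^2)|=2^{\omega(r)}$, we obtain
\begin{align}
\Big(\sum_{\pi\in\cS}w_\pi T_\pi\Big)^2&\leq4\Big(\sum_{r\leq\sqrt Y}\frac{\mu^2(r)}{2^{\omega(r)}r}\Big)\sum_{r\leq\sqrt Y}\frac{\mu^2(r)}r\sum_{\nu\in\cP(r^2)}|\Phi_w(\nu,\theta)|^2\nonumber\\
&\ll(\log Y)^{1/2}\sum_{m\leq Y}\frac1{\sqrt m}\sum_{\nu\in\cP(m)}|\Phi_w(\nu,\theta)|^2.\label{CS}
\end{align}

In the region \eqref{region} we have $y(m,t)\leq1$ for $m\leq Y$, and so $V(y(m,t))\gg1$ by Lemma \ref{lem:V}. By Lemma \ref{lem:heat}(a), this region has mass $\gg1$ for the measure $\prod_jk_{H_j}(\theta_j,t_j)\,d\theta\,d^\times t$. Integrating \eqref{CS} over it and comparing with \eqref{Qsquare} gives
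\begin{equation*}
Q(w)\gg(\log Y)^{-1/2}\Big(\sum_{\pi\in\cS}w_\pi T_\pi\Big)^2.
\end{equation*}
We choose $w_\pi:=T_\pi/D_\pi$. Then $\sum_\pi w_\pi T_\pi=\|w\|^2=\sum_\pi T_\pi^2/D_\pi$, and hence
\begin{equation*}
\Delta\geq\frac{Q(w)}{\|w\|^2}\gg(\log Y)^{-1/2}\sum_{\pi\in\cS}\frac{T_\pi^2}{D_\pi}.
\end{equation*}
By \eqref{lower} and \eqref{norm} we have $T_\pi^2/D_\pi\gg Y^{-1/2}\log Y$ for every $\pi$, which completes the proof.
\end{proof}

\section{Final density computation}\label{sec:final}

\subsection{Summing over boxes}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $a_{g+1}:=0$. Divide $\cS$ into classes according to the conditions
\begin{equation}\label{class}
A_j\leq a_j-a_{j+1}<2A_j\qquad(1\leq j\leq g),
\end{equation}
where each $A_j$ is a power of $2$ in $[1/2,K]$. Fix a class, and put $M_1:=A_1$ and $M_j:=\min\{A_{j-1},A_j\}$ for $j\geq2$. For any weight $c$ in the class, we have $4M_j\leq H_j<8M_j$.

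Tile $\R^g$ by a grid whose cells have side $\eta M_j$ in the $j$-th coordinate. By \eqref{class}, the coordinate $a_g$ lies in an interval of length $A_g$. Once $a_{j+1}$ is confined to an interval of length $\eta M_{j+1}\leq A_j$, the coordinate $a_j$ lies in an interval of length $2A_j$. Hence the class meets $O(\prod_jA_j/M_j)$ cells. Split each cell into at most $2^g$ parts according to $a$ modulo $(2\Z)^g$. Every non-empty part is contained in $\cB(c)$, where $c$ is the weight of any of its members.

Next we bound the corresponding $Y$. At $(c,c)$, the forms $a_j-b_{j+1}$ and $b_j-a_{j+1}$ are $O(A_j)$ for $j<g$, and the form $a_g+b_g$ is $O(A_g)$. The other $2d-3g+1$ forms in \eqref{forms} are $O(K)$. Since $M_j\geq A_{j-1}A_j/K$ for $j\geq2$, we have
\begin{equation*}
A_g\prod_{j<g}A_j^2\leq K^{g-1}\prod_{j=1}^gM_j.
\end{equation*}
Together with \eqref{Ydef}, this gives
\begin{equation*}
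4A_1\leq Y\ll K^{2d-3g+1}\Big(A_g\prod_{j<g}A_j^2\Big)\prod_{j=1}^gM_j\leq K^{2d-2g}\prod_{j=1}^gM_j^2.
\end{equation*}
By Corollary \ref{cor:box}, the class \eqref{class} therefore has
\begin{equation*}
\ll\Big(\prod_{j=1}^g\frac{A_j}{M_j}\Big)\frac{K^{d-g}M_1\cdots M_g}{\sqrt{\log4A_1}}=\frac{K^{d-g}A_1\cdots A_g}{\sqrt{\log4A_1}}
\end{equation*}
members. Summing over the dyadic values of $A_1,\dots,A_g$ gives $|\cS|\ll K^d/\sqrt{\log K}$.
\end{proof}

\subsection{The size of the orthogonal family}

The following count is a routine consequence of \cite{Tai}, and is the only point at which Arthur's classification enters (see Remark \ref{rem:arthur}). Much more refined weight aspect asymptotics are developed in \cite{DGG}.

\begin{lemma}\label{lem:count}
Let $n\geq3$ with $n\not\equiv2\pmod4$. Then $|\cO_n(K)|\gg_nK^d$ for all large $K$.
\end{lemma}

\begin{proof}
Let $\mathbf{G}$ be the split group $\mathrm{Sp}_{2g}$ if $\delta=1$, and the split group $\mathrm{SO}_{2g}$ if $\delta=0$. It has $R(n):=d-g$ positive roots; let $\rho$ be their half-sum. Call $a\in\Z^g$ \emph{spaced} if $a_j-a_{j+1}\geq2$ for $1\leq j\leq g$, where $a_{g+1}=0$. Then $a-\rho$ is a regular dominant weight. Let $W_a$ be the irreducible representation of $\mathbf{G}$ with this highest weight, and let $m(a)$ be the least pairing of $a$ with a positive coroot. Let $\mathrm{EP}(a)$ be the Euler--Poincar\'e characteristic of the level one discrete spectrum of $\mathbf{G}$ with coefficients in $W_a$. We use two facts for spaced $a$.
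\begin{enumerate}[(i)]
\item By \cite[\S\S1 and 4]{Tai}, we have $|\mathrm{EP}(a)|=\sum_\psi e_\psi$. Here $\psi$ runs over the formal sums $\pi_1\boxplus\cdots\boxplus\pi_r$ of orthogonal members of the sets $\cA_{n_i}$, and possibly the trivial character of $\GL_1$, whose archimedean parameters add up to \eqref{parameter}. The integers $e_\psi$ satisfy $0\leq e_\psi\ll1$, and $e_\psi\geq1$ when $r=1$.
\item Arthur's trace formula \cite{Art89}, \cite[\S3]{Tai} writes $\mathrm{EP}(a)$ as a sum over finitely many conjugacy classes, independent of $a$. The non-central elliptic terms and the parabolic terms are $O(\dim W_a/m(a))$ by \cite[Lemmas~6.10 and 6.11]{ST}. The central terms are $O(\dim W_a)$, and they add up to a fixed non-zero multiple of $\dim W_a$ when the center of $\mathbf{G}$ acts trivially on $W_a$.
\end{enumerate}

Let $N_n(a)$ be the number of $\pi\in\cA_n$ of weight $a$. By (i), (ii), and Weyl's dimension formula, $N_n(a)\ll K^{R(n)}$ for spaced $a$ with $a_1\leq K$. Every subsequence of a spaced weight is spaced, so this bound applies to the constituents of any $\psi$ in (i). If $r\geq2$, then $\sum_iR(n_i)\leq R(n)-1$, where $R(1):=0$. Hence the $\psi$ with $r\geq2$ contribute $O(K^{R(n)-1})$ to $|\mathrm{EP}(a)|$.

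Now take $a$ with $K/(2g)\leq a_j-a_{j+1}\leq K/g$ for all $j$, and with $a-\rho\in(2\Z)^g$. The center then acts trivially on $W_a$, and we have $m(a)\gg K$ and $\dim W_a\gg K^{R(n)}$. It follows that $N_n(a)\gg K^{R(n)}$ for large $K$. There are $\gg K^g$ such weights, and $R(n)+g=d$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Corollaries \ref{cor:sym} and \ref{cor:all}]
Let $\mathcal{F}\subset\cO_n(K)$. Join distinct $\pi,\pi'\in\mathcal{F}$ by an edge if $L(1/2,\pi\times\pi')>0$, and let $\mathcal{E}$ be the set of vertices of degree less than $B$. Selecting vertices greedily, we find $\cS\subset\mathcal{E}$ that spans no edge and has $|\cS|\geq|\mathcal{E}|/(B+1)$. The central values are real, so Theorem \ref{thm:main} applies to $\cS$ and gives
\begin{equation*}
|\mathcal{E}|\ll\frac{BK^d}{\sqrt{\log K}}.
\end{equation*}
Both corollaries are trivial for bounded $K$. Taking $\mathcal{F}=\cO_n(K)$ and using Lemma \ref{lem:count} proves Corollary \ref{cor:all}.

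If $f\in\mathcal{H}(K)$ has weight $k$, then $f$ is not dihedral. By Gelbart and Jacquet \cite{GJ}, the lift $\Sym^2f$ is cuspidal, and its archimedean parameter is $\phi_{k-1}\oplus\sgn$. Thus $\Sym^2f\in\cO_3(K)$. The lift determines $f$ up to twist \cite[Theorem~4.1.2]{Ram}, so it is injective in level one. Since $|\mathcal{H}(K)|\sim K^2/48$ and $d=2$, Corollary \ref{cor:sym} follows on taking $\mathcal{F}=\{\Sym^2f:f\in\mathcal{H}(K)\}$.
\end{proof}

\end{document}
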